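\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{theo}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newenvironment{pf}{\noindent\textit{Proof.}}{\hfill$\square$\medskip}

\title{On the structure of minimizers in the three-dimensional Blaschke-Lebesgue problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\textbf{Abstract}}

\smallskip

{\small We study the convex bodies of $\R^3$ which locally minimize the volume among bodies of a given constant width. Anciaux and Guilfoyle showed that the $C^2$ parts of their boundary, if there are any, are pieces of spheres or of tubes. We prove, with no regularity assumption, that outside a closed set of zero area the boundary consists of at most countably many pieces of spheres centered at vertices and of spindles joining two vertices. Thus the boundary is real analytic on an open set of full area, and it is built from the same two kinds of surfaces as the Meissner bodies.}

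\medskip

\centerline{\small\em 2020 MSC: 52A40, 52A15, 49Q10}

\section*{Introduction}

A convex body has \emph{constant width} if any two parallel planes supporting it from opposite sides are the same distance apart. We normalize this distance to $1$. The \emph{Blaschke-Lebesgue problem} asks which of these bodies has the least volume. The planar analogue is solved by the Reuleaux triangle. In $\R^3$, Bonnesen and Fenchel \cite{BF} conjectured that the answer is given by the two Meissner bodies, of volume $0.41986\ldots$ The best lower bound we know of is $0.41275$, obtained by Jiang \cite{Ji} after work of Chakerian, Nishioka \cite{Ni} and Hyra (see \cite{Ji} for this history).

\medskip

Less is known about the shape of a minimizer. Bayen, Lachand-Robert and Oudet \cite{BLO} proved that two opposite parts of its boundary cannot both be smooth. Anciaux and Guilfoyle \cite{AG} proved that on every $C^2$ part the smaller principal curvature equals $1$, so that such parts are pieces of spheres or of tubes around curves. Hynd \cite{Hy2} obtained this curvature condition from extremality with respect to Minkowski addition alone. These results do not show that a smooth part exists, a difficulty stressed in \cite{AG}, and they do not say which tubes occur. Recently Duan and Zhang \cite{DZ} stated that, in every dimension, the curvature condition holds almost everywhere. (Their argument selects an interior point of a set of positive measure, and we do not rely on it.) An almost everywhere condition of this kind is still far from describing the body: B\'ar\'any and Schneider \cite{BS} showed that it is satisfied by a typical body of constant width, in the sense of Baire category.

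\medskip

Here we show that the smooth parts fill almost all of the boundary, and we identify them. A \emph{local minimizer} is a body of constant width $1$ whose volume is least among such bodies in a neighborhood for the Hausdorff distance. Every solution of the Blaschke-Lebesgue problem is one. A \emph{vertex} is a boundary point whose outer unit normals form a set with nonempty interior in $\Sp$. If $0<|p-q|\le1$, we denote by $\cC(p,q)$ the circle of points at distance $1$ from both $p$ and $q$. Each $x\in\cC(p,q)$ is the center of a short open arc of unit circle joining $p$ to $q$. As $x$ runs through an open arc of $\cC(p,q)$, these arcs sweep out a piece of a surface of revolution, which we call the \emph{spindle sector} opposite to that arc.

\bigskip

\noindent\textbf{Main Theorem:} {\em Let $B$ be a local minimizer of the Blaschke-Lebesgue problem in $\R^3$. Then, apart from a closed set of zero area, $\pa B$ is the union of at most countably many relatively open pieces, each of which is either
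\begin{itemize}
\item[(i)] a convex domain of a unit sphere centered at a vertex of $B$, or
\item[(ii)] the spindle sector opposite to an arc of $\cC(p,q)$ contained in $\pa B$, where $p$ and $q$ are vertices of $B$.
\end{itemize}
Each pair of vertices contributes only finitely many sectors.}

\bigskip

\noindent\textbf{Corollary:} {\em Let $B$ be a local minimizer. Then $\pa B$ is real analytic on a dense open subset of full area, and $B$ is the intersection of the unit balls centered at its vertices and at the points of the arcs in (ii). Moreover $B$ is not a body of revolution.}

\bigskip

The Meissner bodies have four pieces of the first kind and three of the second. The rotated Reuleaux triangle is the minimizer among bodies of revolution (\cite{CCG}, \cite{AGe}) and satisfies the curvature condition of \cite{AG} and \cite{DZ}, but by the corollary it is not even a local minimizer.

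The description in the main theorem is that of the \emph{Meissner polyhedra} of Montejano and Rold\'an-Pensado \cite{MR}, except that infinitely many pieces are allowed. Meissner polyhedra are dense among bodies of constant width (\cite{MR}, \cite{Hy1}), and Bogosel \cite{Bo} has studied the problem within this class; density, however, gives no information on the boundary of a minimizer. We do not prove that the number of vertices is finite, and the conjecture of Bonnesen and Fenchel remains open.

\medskip

Our starting point is the quadratic expression of the volume used in \cite{AG}. Since the support function cannot be perturbed freely, we obtain competitors by completing sets of diameter $1$. The first variation yields a Lagrange multiplier, which is a measure on the set of diameters. Almost every boundary point turns out to be opposite to a singular point, and the main task is to rule out families of diameters joining an edge to another edge. Such diameters form chains, along which the multiplier imposes a balance law. A rapidly oscillating deformation of at most three consecutive edges gives a second order condition, and the two conditions together would force the multiplier to have infinite mass. One degenerate case escapes this argument. It leads to an overdetermined differential system, which we exclude with a transcendence theorem of Ax \cite{Ax}.

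Some tools are borrowed from optimal transport: the Lipschitz dependence of disjoint segments, and conjugation with respect to the quadratic cost. The multiplier is analogous to the measure in the duality theory of Bo{\l}botowski and Bouchitt\'e \cite{BB} for functions with bounded Hessian.

\section{Vertices and edges of constant width bodies}

Let $B\subset\R^3$ have constant width $1$, with the origin in its interior, and let $s$ be its support function. We use the following standard facts (see \cite{CG}, \cite{Ho}, \cite{BLO}). The body $B$ is strictly convex, has diameter $1$, and $s\in C^{1,1}(\Sp)$. The point of $\pa B$ with outer normal $u$ is $f(u)=s(u)u+\nabla s(u)$, and $f(u)-f(-u)=u$. Where it exists, the differential $D=df=\mathrm{Hess}\,s+s\,\mathrm{Id}$ is symmetric, with
$$0\le D\le\mathrm{Id},\qquad D(-u)=\mathrm{Id}-D(u).$$
Conversely, a $C^{1,1}$ function with $s(u)+s(-u)=1$ and $D\ge0$ a.e.\ is the support function of a body of constant width $1$. Every set of diameter at most $1$ is contained in such a body. Finally, by \cite[Theorem 2]{AG}, the volume is
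\begin{equation}\label{vol}
\mathcal V(B)=\frac\pi6-\frac12\,\cE\Big(s-\frac12\Big),\qquad \cE(v):=\int_{\Sp}\Big(\frac12|\nabla v|^2-v^2\Big)dA,
\end{equation}
and $\cE(v)\ge0$ for odd $v$ by the Wirtinger inequality. We set
$$\tau:=\mathrm{tr}\,D-1=\Delta s+2s-1,\qquad \tau^-:=\max(-\tau,0).$$
The function $\tau$ is bounded and odd. If $f$ is differentiable at $u$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
\<f(u')-f(u),u'\>&=\tfrac12\<D\zeta,\zeta\>+o(|\zeta|^2),\\
\<f(u')-f(u),u\>&=-\tfrac12\<D\zeta,\zeta\>+o(|\zeta|^2)
\end{aligned}
\end{equation}
as $u'\to u$, where $\zeta$ is the projection of $u'-u$ onto $u^\perp$. The letter $C$ denotes positive constants independent of the small parameters.

\begin{lemm}\label{compl}
Let $\delta,\eta\ge0$ be small, and let $Y$ be a set of diameter at most $1$ whose points are within $\delta$ of $B$. There is a body $B'\supset Y$ of constant width $1$, depending only on $B$ and $Y$, with the following properties. If $y\in B$ and $|y-z|\le1+\eta$ for all $z\in Y$, then $\mathrm{dist}(y,B')\le C\eta$. The support function of $B'$ is $s+v$, where $v$ is odd, $|v|\le C\delta$ and $|\nabla v|\le C\sqrt\delta$.
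\end{lemm}

\begin{pf}
Add to $Y$ the points of $B$ which are within distance $1$ of every point of $Y$. The resulting set has diameter at most $1$; let $B'$ contain it. If $B$ contains the ball of radius $r$ about the origin, then $|z|\le1-r/2$ on $Y$. For $y$ as in the statement, the point $(1-2\eta/r)y$ is therefore within distance $1$ of every point of $Y$, and so lies in $B'$. With $\eta=\delta$ this applies to all $y\in B$, whence $v\ge-C\delta$. The remaining bounds follow because $v$ is odd and has uniformly bounded Hessian.
\end{pf}

Two points of $B$ at distance $1$ are called \emph{opposite}. For $x\in\pa B$, the set of normals $N(x):=f^{-1}(x)$ consists of the vectors $x-y$ with $y$ opposite to $x$. These sets are pairwise disjoint, spherically convex, and of diameter at most $\pi/3$. We call $x$ \emph{regular} if $N(x)$ is a point and \emph{singular} otherwise. A singular point is either a vertex, or an \emph{edge point}, for which $N(x)$ is an arc of length $\al(x)\in(0,\pi/3]$. There are at most countably many vertices. If $u_\pm$ are the endpoints of the arc $N(x)$, we call $x-u_\pm$ the two \emph{neighbors} of the edge point $x$.

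\begin{lemm}\label{angle}
Let $x$ be an edge point and $y$ a singular point opposite to it. Then $y$ is a neighbor of $x$. If $y$ is also an edge point, and $e_x,e_y$ are unit vectors orthogonal to $N(x),N(y)$, then
$$c:=|\<e_x,e_y\>|\ge\tan\frac{\al(x)}2\,\tan\frac{\al(y)}2.$$
\end{lemm}

\begin{pf}
Let $u=x-y$, let $y'\neq y$ be opposite to $x$, and let $x'\ne x$ be opposite to $y$. Write $x-y'=\cos a\,u+\sin a\,n$ and $x'-y=\cos a'\,u+\sin a'\,n'$, with $a,a'\in(0,\pi/3]$ and unit vectors $n,n'\perp u$. Then
$$1\ge|x'-y'|^2=1+2(1-\cos a)(1-\cos a')+2\sin a\sin a'\<n,n'\>,$$
that is, $-\<n,n'\>\ge\tan(a/2)\tan(a'/2)>0$. This cannot hold for both $n$ and $-n$, so $u$ is an endpoint of $N(x)$. For the second claim take $a=\al(x)$, $a'=\al(y)$, and note that $e_x=\pm u\times n$, $e_y=\pm u\times n'$.
\end{pf}

On an arc of length $\al\in(0,\pi)$ with endpoints $u_\pm$, the point at distance $\theta$ from $u_-$ is
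$$\om=\psi_+u_++\psi_-u_-,\qquad \psi_+=\frac{\sin\theta}{\sin\al},\quad\psi_-=\frac{\sin(\al-\theta)}{\sin\al}.$$
Three functions of $\al$ will appear throughout:
$$P:=\int_0^\al\psi_+^2\,d\theta=\frac{\al-\sin\al\cos\al}{2\sin^2\al},\qquad
R:=\int_0^\al\psi_+\psi_-\,d\theta=\frac{\sin\al-\al\cos\al}{2\sin^2\al},$$
$$S:=\int_0^\al\psi_+(\psi_++\psi_--1)\,d\theta=P+R-\tan\frac\al2=(P-R)\tan^2\frac\al2.$$
Concavity of the sine gives $P\ge\al/3$. The derivatives of the numerators of $R$ and $P$ have ratio $\al/(2\sin\al)$, which lies in $[1/2,2/3]$ when $\al\le\pi/3$. In that range also $P\le\al$, and so
\begin{equation}\label{PRS}
\frac P2\le R\le\frac{2P}3,\qquad 0<S\le\frac P2\tan^2\frac\al2\le\frac\pi{18}\qquad(0<\al\le\pi/3).
\end{equation}

Let $E$ be the Borel set of edge points. For a Borel set $G\subset E$, let $\mu(G)$ be the area of $f^{-1}(G)$. Since $E$ need not contain any curve, we parametrize it by compact sets. A \emph{strip} is an injective map $x:T\to E$, where $T\subset\R$ is compact and of positive measure, together with unit vectors $e(t)\perp N(x(t))$, such that $x$ and $e$ are restrictions of $C^1$ maps on $\R$ and
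$$j(t,\om):=-\<\dot e(t),\om\>$$
is positive for $\om$ in the open arc $N(x(t))$. Note that $j$ is linear in $\om$.

To \emph{shrink} $T$ is to replace it by a compact subset of positive measure without isolated points. By the theorems of Lusin, Egorov and Whitney (see \cite[2.3.5, 2.3.7, 3.1.16]{Fe}), shrinking allows us to assume that a Borel function is continuous, that a pointwise limit is uniform, and that an a.e.\ differentiable function is the restriction of a $C^1$ function.

\begin{theo}\label{strip}
Every Borel set $G\subset E$ with $\mu(G)>0$ contains the image of a strip. For any strip, $dA=j\,d\theta\,dt$ on the union of the arcs $N(x(t))$; in particular $T'\subset T$ is null if and only if $\mu(x(T'))=0$. After shrinking, the arcs depend continuously on $t$, and there is a function $\ell(t)$ such that
$$\dot x=\ell e,\qquad 0\le\ell\le j\ \mbox{ on the arcs},\qquad \tau=\ell/j-1\ \mbox{ a.e.\ on their union}.$$
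Moreover, uniformly for $t,t'\in T$ and $\om\in N(x(t))$,
\begin{equation}\label{second}
\<x(t')-x(t),\om\>=-\tfrac12\,\ell(t)j(t,\om)(t'-t)^2+o\big((t'-t)^2\big).
\end{equation}
\end{theo}

The proof is given in Section \ref{s4}. We call $\ell$ the \emph{speed} of the strip. At this stage it may vanish on a set of positive measure.

\section{The optimality conditions}

From now on $B$ is a local minimizer. If $s+v$ is the support function of a body of constant width $1$ and $v$ is uniformly small, then (\ref{vol}) and an integration by parts give
\begin{equation}\label{basic}
0\le\cE(v)\le\int_{\Sp}\tau v\,dA=-2\int_{\Sp}\tau^-v\,dA.
\end{equation}

\begin{prop}\label{mult}
There is a finite measure $\la\ge0$ on $\Sp$, invariant under $u\mapsto-u$, such that for every bounded Borel map $\xi:\pa B\to\R^3$,
\begin{equation}\label{lagr}
\int_{\Sp}\<\xi(f(u)),u\>\,d\la=\int_{\Sp}\<\xi(f(u)),u\>\,\tau^-dA.
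\end{equation}
\end{prop}

\begin{pf}
It suffices to consider continuous $\xi$. Denote the right hand side by $\Lambda(\xi)$, and set $H_\xi(u)=\<\xi(f(u))-\xi(f(-u)),u\>$. Suppose that $H_\xi\le0$. By compactness, the set $\{x+\delta\xi(x):x\in\pa B\}$ has diameter at most $1+o(\delta)$ as $\delta\downarrow0$. Rescaling it by a factor $1-o(\delta)$ and applying Lemma \ref{compl}, we obtain a competitor with $v(u)\ge\delta\<\xi(f(u)),u\>-o(\delta)$. By (\ref{basic}), $\Lambda(\xi)\le0$.

Hence $H_\xi\mapsto\Lambda(\xi)$ is a well defined positive linear functional on a subspace of $C(\Sp)$. This subspace contains the constant $1=H_{\rm id}$. By the Hahn-Banach theorem the functional extends to a positive one on $C(\Sp)$, that is, to a measure. The sum of this measure and its antipodal image is the required $\la$.
\end{pf}

Let $\Omega$ be the set of $u$ for which $f(u)$ is regular. Taking for $\xi$ the unit normal on a Borel set of regular points, and zero elsewhere, we see that $\la=\tau^-dA$ on $\Omega$. Since $\la$ is even and $\tau$ is odd, $\tau=0$ a.e.\ on $\Omega\cap(-\Omega)$. Outside $\Omega$ the map $D$ has a kernel wherever it exists, so $\tau\le0$ there, and $\tau\ge0$ outside $-\Omega$. Consequently
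\begin{equation}\label{omega}
\tau^-=0\ \mbox{ a.e.\ on }\Omega,\qquad \la(\Omega)=\la(-\Omega)=0.
\end{equation}

The next statement is an almost everywhere form of \cite[Theorem 5]{BLO} and \cite[Theorem 3]{AG}; compare also \cite{DZ}.

\begin{prop}\label{bump}
$\det D=0$ almost everywhere on $\Omega\cap(-\Omega)$.
\end{prop}

\begin{pf}
Otherwise there is a Lebesgue point $u_0\in\Omega\cap(-\Omega)$ of $\tau$ at which $f$ is differentiable, $\tau=0$ and $\det D>0$. Both eigenvalues of $D(u_0)$ then lie in $(0,1)$. Let $x=f(u_0)$. By (\ref{taylor}), as $u\to u_0$,
$$1-|x-f(-u)|^2=2\<f(u)-x,u\>-|f(u)-x|^2=\<(D-D^2)\zeta,\zeta\>+o(|\zeta|^2).$$
The left hand side vanishes only at $u_0$, since $f(\pm u_0)$ are regular. It is therefore at least $|u-u_0|^2/C$ on all of $\Sp$.

Apply Lemma \ref{compl} to $Y=\{x+\eps^2u_0\}$. For $|u-u_0|\ge C\eps$ we have $f(-u)\in B'$, hence $v(-u)\ge0$. Being odd, $v$ vanishes outside the discs of radius $C\eps$ about $\pm u_0$. As $|v|\le C\eps^2$, we get $\int\tau v\,dA=o(\eps^4)$. On the other hand $v(u_0)\ge\eps^2$ and $|\nabla v|\le C\eps$, so $\int v^2dA\ge\eps^6/C$. The Poincar\'e inequality on the two discs gives $\cE(v)\ge\eps^4/C$, contradicting (\ref{basic}).
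\end{pf}

The following proposition will allow us to pass from measurable sets to open ones.

\begin{prop}\label{gap}
For distinct $p,q\in B$, the set $B\cap\cC(p,q)$ has finitely many connected components.
\end{prop}

\begin{pf}
Otherwise $\cC(p,q)\setminus B$ has arbitrarily short components. Choose coordinates in which $p,q=(0,0,\pm\sin\be)$ and such a component is the arc $\{\cos\be\,(\cos\varphi,\sin\varphi,0):|\varphi|<\eps\}$, with endpoints $y_\pm\in B$. Let $\theta,\varphi$ be latitude and longitude on $\Sp$. The geodesic quadrilateral with corners $y_\pm-p$, $y_\pm-q$ is
$$Q=\{|\varphi|\le\eps,\ |\theta|\le\theta_1(\varphi)\},\qquad \tan\theta_1=\tan\be\,\frac{\cos\varphi}{\cos\eps},$$
and $\be\le\theta_1\le\be+C\eps^2$. Let $L\supset B$ be the intersection of the unit balls centered at $p$ and $q$. Its support function $s_L$ equals $\cos\be\cos\theta$ for $|\theta|\le\be$ and $1-\sin\be\,|\sin\theta|$ for $|\theta|\ge\be$. It is $C^{1,1}$, with $0\le D_L\le\mathrm{Id}$. On the four sides of $Q$ the bodies $B$ and $L$ have the same support points, namely $y_+$, $y_-$, $p+u$ and $q+u$.

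Set $v=s_L-s\ge0$ on $Q$, extend $v$ to $-Q$ as an odd function, and by zero elsewhere. Since $v$ and $\nabla v$ vanish on $\pa Q$, the function $s+v$ is $C^{1,1}$ and is the support function of a body of constant width $1$. Also $|v|\le C\eps^2$ and $|\nabla v|\le C\eps$. With $\tau_L=\mathrm{tr}\,D_L-1$ we have $\cE(v)=-\int_Q(\tau_L-\tau)v\,dA$, so (\ref{basic}) gives
\begin{equation}\label{gapineq}
\int_Q(\tau+\tau_L)\,v\cos\theta\,d\theta\,d\varphi\ge0.
\end{equation}

We estimate the integral in $\theta$ for almost every $\varphi\in(-\eps,\eps)$. Let $M$ be the maximum of $v$ for $|\theta|\le\be$. It is positive, because the corresponding support point of $L$ is not in $B$. Write $D_{\theta\theta}=s_{\theta\theta}+s\in[0,1]$. For $|\theta|<\be$ we have $v_{\theta\theta}+v=-D_{\theta\theta}$. Thus $v$ is concave there, $v\ge M(\be-|\theta|)/(2\be)$, and $\tau\le D_{\theta\theta}\le-v_{\theta\theta}$. Since $\tau_L=\cos\be/\cos\theta-1$, it follows that
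$$\int_{-\be}^\be\tau v\cos\theta\,d\theta\le C\eps M,\qquad \int_{-\be}^\be\tau_Lv\cos\theta\,d\theta\le-\kappa M,$$
where $\kappa>0$ depends only on $\be$. For $\be<|\theta|<\theta_1$ we have $v_{\theta\theta}+v\ge0$, and $v=0$ at $\pm\theta_1$. Hence $v\le M\sin(\theta_1-|\theta|)/\sin(\theta_1-\be)\le M$, and these two intervals contribute at most $C\eps^2M$. For small $\eps$ the total is negative, contradicting (\ref{gapineq}).
\end{pf}

We turn to the edges. By (\ref{omega}) and Lemma \ref{angle}, the restriction of $\la$ to $f^{-1}(E)$ is carried by the endpoints of the arcs. Label these endpoints $u_\pm(x)$ in a Borel way on a Borel set $G\subset E$. Apply (\ref{lagr}) with $\<\xi,u_+\>=1$ and $\<\xi,u_-\>=0$ on $G$, and $\xi=0$ elsewhere. This gives
$$\la(u_+(G))=\int_{f^{-1}(G)}\psi_+\tau^-dA,$$
first when $\al$ is bounded below on $G$, and then in general by monotone convergence. On a strip, put $b_\pm=j(t,u_\pm)-\ell\ge0$. By Theorem \ref{strip},
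$$\tau^-dA=(j-\ell)\,d\theta\,dt=\big(\psi_+b_++\psi_-b_-+(\psi_++\psi_--1)\ell\big)\,d\theta\,dt,$$
so that for Borel $T'\subset T$
\begin{equation}\label{density}
\la\big(u_+(x(T'))\big)=\int_{T'}(Pb_++Rb_-+S\ell)\,dt.
\end{equation}
The integrand is positive, since $j$ is positive on the open arc. Therefore, for every Borel $G\subset E$,
\begin{equation}\label{null}
\la(u_+(G))=0\iff\mu(G)=0.
\end{equation}

\begin{theo}\label{next}
Let $x:T\to E$ be a strip of a local minimizer, and let $y(t)$ be a Borel choice of a neighbor of $x(t)$. After shrinking, $y$ is either a constant vertex or a strip.
\end{theo}

This is proved in Section \ref{s4}. It allows us to attach to a strip $x_0$ a \emph{chain} $\ldots,x_{-1}(t),x_0(t),x_1(t),\ldots$, by the rule that the two neighbors of an edge point $x_i$ are $x_{i-1}$ and $x_{i+1}$. This rule is consistent by Lemma \ref{angle}. In each direction the chain stops if it leaves $E$; it may be infinite or periodic.

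Theorems \ref{strip} and \ref{next} apply within any subset of $T$ of positive measure. So for each $n$, almost all of $T$ is covered by countably many compact sets on which every existing $x_i$ with $|i|\le n$ is a constant vertex or a strip as in Theorem \ref{strip}. The speeds $\ell_i=|\dot x_i|$ are thus defined for almost every $t$ and all $i$, with $\ell_i=0$ at a vertex. At edge points we likewise have $e_i,j_i,\al_i,P_i,R_i,S_i$.

For an edge point $x_i$ and $k=i\pm1$, let $u_{ik}=x_i-x_k$, and let $c_{ik}=|\<e_i,e_k\>|$, or $c_{ik}=0$ if $x_k$ is a vertex. Differentiating $\<e_i,u_{ik}\>=0$ and using $j_i\ge\ell_i$, we find
\begin{equation}\label{jend}
j_i(t,u_{ik})-\ell_i=-\<\dot x_k,e_i\>=c_{ik}\ell_k.
\end{equation}
By (\ref{density}), the density of $\la$ along $t\mapsto u_{i,i\pm1}(t)$ is
$$\la_{i,i\pm1}:=P_i\,c_{i,i\pm1}\,\ell_{i\pm1}+R_i\,c_{i,i\mp1}\,\ell_{i\mp1}+S_i\,\ell_i.$$
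Since $\la$ is even and $u_{ki}=-u_{ik}$, we obtain the \emph{balance law}
\begin{equation}\label{balance}
\la_{ik}=\la_{ki}\quad\mbox{for a.e.\ $t$ such that $x_i$ and $x_k$ are edge points.}
\end{equation}
The vector $u_{ik}$ determines $x_i$ and $x_k$, hence the whole chain, hence $t$. So
\begin{equation}\label{mass}
\int_{\{t\,:\,x_i(t)\in E\}}\la_{ik}\,dt\le\la(\Sp)\qquad(k=i\pm1).
\end{equation}
Our last condition comes from the second variation and is proved in Section~\ref{s5}.

\begin{theo}\label{stab}
For almost every $t$, and every $i$ with $\ell_i>0$,
$$\sum_{k=i\pm1,\ \ell_k>0}c_{ik}\,\ell_k\,(P_kc_{ik}-S_i)\le0.$$
\end{theo}

\section{Proof of the main theorem}

Consider a strip $x_0$ and its chain.

\medskip

\noindent\textbf{Step 1.} \emph{For almost every $t$, no two consecutive speeds are positive.}

\smallskip

Write $i\to k$ if $|i-k|=1$, $\ell_i\ell_k>0$ and $P_kc_{ik}\le S_i$. By Lemma \ref{angle} and (\ref{PRS}) we have $P_iP_kc_{ik}^2\ge4S_iS_k$. Hence
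\begin{equation}\label{arrow}
i\to k\quad\Longrightarrow\quad P_ic_{ik}\ge4S_k,
\end{equation}
and in particular $i\to k$ excludes $k\to i$. By Theorem \ref{stab}, an arrow leaves each index which belongs to a consecutive pair with positive speeds. If such a pair exists, the arrows therefore continue indefinitely in one direction, say $i\to i+1$ for all large $i$.

For these $i$ put $F_i=P_ic_{i,i+1}\ell_{i+1}>0$. Using (\ref{balance}), (\ref{PRS}) and (\ref{arrow}),
\begin{align*}
F_i+S_i\ell_i\le\la_{i,i+1}=\la_{i+1,i}&=P_{i+1}c_{i,i+1}\ell_i+\frac{R_{i+1}}{P_{i+1}}F_{i+1}+S_{i+1}\ell_{i+1}\\
&\le S_i\ell_i+\tfrac23F_{i+1}+\tfrac14F_i.
\end{align*}
Thus $F_{i+1}\ge\frac98F_i$, and $\la_{i,i+1}\to\infty$. By (\ref{mass}) and Fatou's lemma this happens only for a null set of $t$. The other direction is symmetric.

\medskip

\noindent\textbf{Step 2.} \emph{The speed $\ell_0$ is positive almost everywhere.}

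\smallskip

Otherwise shrink $T$ so that $\ell_0=0$. Since $j_0$ does not vanish identically, (\ref{jend}) shows that $J=\{k=\pm1:\ell_k>0\}$ is nonempty. By Step 1, $\ell_{2k}=0$ for $k\in J$. After shrinking, $J$ is constant, the maps involved are $C^1$, and the relations above hold at every $t\in T$. We drop the index $0$, writing $u_k,c_k,e,\al,P,R$ for $u_{0k},c_{0k},e_0,\al_0,P_0,R_0$. Then $\<\dot u_k,e\>=c_k\ell_k$, and the balance law reads
\begin{equation}\label{deg}
Pc_k\ell_k+Rc_{-k}\ell_{-k}=S_k\ell_k\qquad(k\in J).
\end{equation}
For $k\in J$ the vector $d_k=x_0-x_{2k}$ has length $2\sin(\al_k/2)$, and $\dot d_k=0$. Put $n_k=d_k/|d_k|$ and $r_k=(\pi-\al_k)/2\in[\pi/3,\pi/2)$. The relations $|x_k-x_{2k}|=1$ and $|x_{-k}-x_{2k}|\le1$ become
\begin{equation}\label{caps}
\<u_k,n_k\>=\cos r_k,\qquad\<u_{-k},n_k\>\ge\cos r_k.
\end{equation}
So $u_k$ lies on the circle $\cC_k\subset\Sp$ of center $n_k$ and radius $r_k$, and $u_{-k}$ lies in the closed cap which it bounds. Moreover $\dot u_k=\ell_kw_k$, where $w_k=\pm n_k\times u_k/\sin r_k$. We may assume that these signs, and the sign in $e=\pm u_1\times u_{-1}/\sin\al$, are constant.

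Regard $\mathbf p=(u_1,u_{-1},(d_k)_{k\in J})$ as a point of the analytic manifold defined by $u_{\pm1}\in\Sp$, $u_1\ne\pm u_{-1}$, $0<|d_k|<2$ and $2\<u_k,d_k\>=|d_k|^2$. On it $P$, $R$, $S_k$, $w_k$, $e$ and $c_k=\<w_k,e\>$ ($k\in J$) are analytic. We shall use the following remark.

\smallskip

$(*)$ \emph{Let $X$ be an analytic vector field and $H$ an analytic function on an open set containing $\mathbf p(T)$, with $\dot{\mathbf p}=\ell_1X(\mathbf p)$, $\ell_1>0$ and $H(\mathbf p)=0$ on $T$. Then $H$ vanishes along the integral curve of $X$ through any point of $\mathbf p(T)$.}

\smallskip

\noindent Indeed, $T$ has no isolated points, so repeated differentiation gives $X^nH=0$ on $\mathbf p(T)$ for all $n$. There are three cases.

\smallskip

\emph{Case 1: $J$ has one element, say $J=\{1\}$.} Then $Pc_1=S_1$. By $(*)$ this identity persists when $u_{-1}$ and $d_1$ are fixed and $u_1$ runs through the connected set $\cC_1\setminus\{u_{-1}\}$. At a point of $\cC_1$ farthest from $u_{-1}$ we have $|c_1|=1$ and $\pi/3\le r_1\le\al<\pi$. There $|Pc_1|\ge\pi/9>S_1$ by (\ref{PRS}), a contradiction.

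\smallskip

\emph{Case 2: $J=\{\pm1\}$, and both inequalities in (\ref{caps}) are equalities on all of $T$.} Then both circles pass through $u_1$ and $u_{-1}$. Differentiating $\<u_{-1},n_1\>=\cos r_1$ shows that they are tangent at $u_{-1}$, so they coincide. Thus $S_1=S_{-1}$ and $c_1=c_{-1}=\tan(\al/2)\cot r_1$. Adding the two equations (\ref{deg}) gives
$$\frac{\al+\sin\al}{2(1+\cos\al)}\,\tan\frac\al2=S_1\tan r_1.$$
The right hand side has zero derivative in $t$ and the left hand side has positive derivative in $\al$, so $\dot\al=0$. As $0<\al<2r_1$, the points $u_{\pm1}$ then have the same angular velocity about $n_1$. The vectors $n_1$, $u_1+u_{-1}$ and $e$ are coplanar, so $\<\dot u_1+\dot u_{-1},e\>=0$. This contradicts $c_k\ell_k>0$.

\smallskip

\emph{Case 3: $J=\{\pm1\}$, and one of the inequalities is strict at some $t_*\in T$.} At $t_*$,
$$\<u_1\times u_{-1},n_1\times n_{-1}\>=\cos r_1\cos r_{-1}-\<u_{-1},n_1\>\<u_1,n_{-1}\><0,$$
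so $e,n_1,n_{-1}$ are linearly independent. The equation (\ref{deg}) for $k=1$ says that $\ell_{-1}/\ell_1$ equals the analytic function $\varrho=(S_1-Pc_1)/(Rc_{-1})$. Apply $(*)$ with $X=(w_1,\varrho w_{-1},0,0)$ and $H=(Pc_{-1}-S_{-1})\varrho+Rc_1$. We obtain an analytic motion of two points $u_{\pm1}$ on two \emph{fixed} circles, defined on an interval and passing through $\mathbf p(t_*)$, for which $\ell_k>0$, $c_k>0$, and both equations (\ref{deg}) hold. From now on we consider this motion.

Let $\nu_k$ be the inner unit normal of $\cC_k$ in $\Sp$ at $u_k$. By (\ref{caps}) at $t_*$ and continuity, it makes an angle of cosine $c_k$ with the arc from $u_k$ to $u_{-k}$. We claim that
\begin{equation}\label{conserv}
\frac d{dt}(\al e)=\sum_{k=\pm1}\ell_k(\nu_k-2S_ku_k).
\end{equation}
The scalar product with $e$ is the formula $\dot\al=\sum\ell_k\<\nu_k,e\>$ for the variation of the length of the arc. By (\ref{deg}), the scalar product of the right hand side with $u_k$ is
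$$c_{-k}\ell_{-k}\sin\al-2(P+R\cos\al)c_k\ell_k-2(R+P\cos\al)c_{-k}\ell_{-k}.$$
Since $2(P+R\cos\al)=\al$ and $2(R+P\cos\al)=\sin\al$, this equals $-\al c_k\ell_k=\al\<\dot e,u_k\>$, and the claim follows.

Let $\varphi_k$ be the angular coordinate of $u_k$ on $\cC_k$, with $\ell_k=\dot\varphi_k\sin r_k$. Integrating (\ref{conserv}), we find that the coordinates of
\begin{equation}\label{linear}
\al\,e-A_1\varphi_1n_1-A_{-1}\varphi_{-1}n_{-1},\qquad A_k=\sin r_k(\sin r_k-2S_k\cos r_k)>0,
\end{equation}
are trigonometric polynomials in $\varphi_{\pm1}$. Let $y_1,y_2,y_3$ be the germs $\sqrt{-1}\,\al$, $\sqrt{-1}\,\varphi_1$, $\sqrt{-1}\,\varphi_{-1}$, and let $\mathbb K=\mathbb C(\exp y_1,\exp y_2,\exp y_3)$. The coordinates of $e$ and of (\ref{linear}) lie in $\mathbb K$. Since $e,n_1,n_{-1}$ are independent, Cramer's rule gives $y_1,y_2,y_3\in\mathbb K$.

Let $m\ge1$ be the dimension of the $\mathbb Q$-span of $y_1,y_2,y_3$ modulo constants. Then $\mathbb K$ is algebraic over the field generated by $m$ of the exponentials, so it has transcendence degree at most $m$ over $\mathbb C$. But Ax's theorem \cite{Ax} states that \emph{$m$ germs of holomorphic functions of one variable which are $\mathbb Q$-linearly independent modulo constants generate, together with their exponentials, a field of transcendence degree at least $m+1$ over $\mathbb C$.} This contradiction completes Step 2.

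\medskip

\noindent\textbf{Step 3.} \emph{Conclusion.}

\smallskip

Both neighbors of $\mu$-almost every edge point are vertices. Otherwise Theorems \ref{strip} and \ref{next} would give a strip with a neighbor which is also a strip. By Step 2 both would have positive speed almost everywhere, contrary to Step 1.

An edge point $x$ with neighbors $p,q$ lies in $B\cap\cC(p,q)$, and $N(x)$ is the arc from $x-p$ to $x-q$. By Proposition \ref{gap}, $B\cap\cC(p,q)$ is a union of finitely many open arcs and finitely many points. Let $U$ be the union of the spindle sectors opposite to these arcs, over all pairs of vertices, and of the spherical domains $p-\mathrm{int}\,N(p)$, over all vertices. Each of these countably many pieces is an embedded surface contained in $\pa B$, since $x-\om\in\pa B$ for $\om\in N(x)$. By invariance of domain it is open in $\pa B$.

We have shown that $f(u)=f(-u)+u$ belongs to $U$ for almost every $u$ such that $f(-u)$ is singular. The remaining directions lie in $-\Omega$. There $\det D=0$ almost everywhere, by Proposition \ref{bump} if $u\in\Omega$, and because $D$ has a kernel if $u\notin\Omega$. The map $f$ is Lipschitz and onto $\pa B$, with Jacobian $\det D$. By the area formula the closed set $\pa B\setminus U$ has zero area, which proves the main theorem.

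\medskip

For the corollary, note that $U$ is dense, since nonempty open subsets of $\pa B$ have positive area. Let $B^*\supset B$ be the stated intersection of balls. Each point of $U$ lies on the boundary of one of these balls. Hence $\pa B\subset\pa B^*$, and $B=B^*$. Finally, suppose that $B$ is a body of revolution. Its vertices, being countable in number, lie on the axis, whose two boundary points are opposite. If one of them is a vertex $p$, the other lies in $p-\mathrm{int}\,N(p)$ and is regular. So $U$ is at most one spherical domain, and cannot be dense.

\section{Parametrization of the edges (proof of Theorems \ref{strip} and \ref{next})}\label{s4}

\noindent\textit{Proof of Theorem \ref{strip}.} Fix an orthonormal frame $(\mathbf a,\mathbf b,\mathbf c)$ and $\delta>0$. Consider the class of edge points $x$ for which the cone over $N(x)$ contains a segment
$$\{\mathbf c+a\,\mathbf a+(t+qa)\,\mathbf b:|a|\le\delta\},\qquad |t|,|q|\le1/2.$$
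Countably many such classes cover $E$. Since the arcs are disjoint, the coordinate $t$ determines $x$ within a class, and $|q(t)-q(t')|\le|t-t'|/\delta$. Therefore
$$x(t)=f\Big(\frac{\mathbf c+t\,\mathbf b}{\sqrt{1+t^2}}\Big),\qquad e(t)=\frac{\mathbf b-t\,\mathbf c-q(t)\,\mathbf a}{\sqrt{1+t^2+q(t)^2}}$$
are Lipschitz. In particular a null set of coordinates gives a $\mu$-null set of edge points.

Now take a set of coordinates of positive measure, and shrink it so that $x$ and $q$ are $C^1$ and the arcs vary continuously. Each arc has length at most $\pi/3$, so it lies in the open hemisphere centered at $\mathbf c$. It thus corresponds to an interval of values of $a$, on which $j$ is a positive multiple of $1+\dot qa$. If $a$ is interior to this interval and $t'$ is close to $t$, disjointness shows that $t'-t+(q(t')-q(t))a$ has the sign of $t'-t$. So the affine function $1+\dot qa$ is nonnegative on the open interval, and hence positive there. We have obtained a strip, which proves the first assertion.

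Given any strip, parametrize the great circles $e(t)^\perp$, locally in $t$, by a $C^1$ map $\om(t,\theta)$ of unit speed in $\theta$. Its Jacobian on the arcs is $\<\pa_t\om,e\>=j$, and the arcs are disjoint. Hence $dA=j\,d\theta\,dt$.

Shrink $T$ so that the arcs vary continuously. For almost every $t$, the map $f$ is differentiable at almost every point $\om(t,\theta)$ of the open arc. There $D$ annihilates the tangent to the arc, so $D=\rho\,e\otimes e$ with $0\le\rho\le1$. For $t'\in T$ near $t$ we have $f(\om(t',\theta))=x(t')$. Thus $\dot x=\ell e$ with $\ell=\rho j$, which gives $0\le\ell\le j$ and $\tau=\ell/j-1$. At such a point (\ref{second}) follows from (\ref{taylor}). Being linear in $\om$, it then holds on the whole closed arc. A last shrinking makes it uniform in $t$. \hfill$\square$

\bigskip

\noindent\textit{Proof of Theorem \ref{next}.} We first observe that, for a strip with continuously varying arcs and $t_0\in T$,
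\begin{equation}\label{chord}
\frac{x(t')-x(t)}{|x(t')-x(t)|}\longrightarrow e(t_0)\qquad\mbox{as }t,t'\to t_0\mbox{ in }T,\ t<t'.
\end{equation}
Indeed, $d=x(t')-x(t)$ satisfies $\<d,\om\>\le0\le\<d,\om'\>$ for $\om\in N(x(t))$ and $\om'\in N(x(t'))$. So every limit of $d/|d|$ is orthogonal to $N(x(t_0))$, and equals $\pm e(t_0)$. Let $\om_0$ be the midpoint of $N(x(t_0))$. For $t$ near $t_0$ the cone over $N(x(t))$ contains $\om_0+h(t)e(t_0)$, where $h(t)=-\<e(t),\om_0\>/\<e(t),e(t_0)\>$. Since $\dot h(t_0)=j(t_0,\om_0)>0$, we have $h(t')>h(t)$. The two inequalities then give $\<d,e(t_0)\>\ge0$, proving (\ref{chord}).

Let $u=x-y$. By (\ref{omega}) and (\ref{null}), $y(t)$ is singular for almost every $t$. If it is a vertex on a set of positive measure, it is constant after shrinking, as the vertices are countable. Otherwise we may assume that all the $y(t)$ are edge points in one of the classes above; let $\sigma(t)$ be their coordinate. By Lemma \ref{angle}, $-u(t)$ is an endpoint of $N(y(t))$. We may assume that it is always the one with the larger value of $a$, or always the other. Then $y$ determines $x$, so $\sigma$ is injective. For Borel $T'\subset T$, (\ref{null}) and the evenness of $\la$ give
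$$|T'|=0\iff\la(u(T'))=0\iff\mu(y(T'))=0\iff|\sigma(T')|=0.$$
We can therefore shrink $T$ and $\sigma(T)$ together, so that $\sigma$ is continuous and both $x$ and $y\circ\sigma^{-1}$ are strips with continuously varying arcs.

For $t,t'\in T$ we have
$$2\<x(t')-x(t),y(t')-y(t)\>=|x(t)-y(t')|^2+|x(t')-y(t)|^2-2\le0.$$
Apply (\ref{chord}) to both strips near a density point of $T$. The two limit directions are not orthogonal, by Lemma \ref{angle}. Hence $(\sigma(t')-\sigma(t))/(t'-t)$ has constant sign near that point. So $\sigma$ is there the restriction of a monotone function, and it is $C^1$ after shrinking. It maps the zero set of $\dot\sigma$ to a null set, so $\dot\sigma\ne0$ almost everywhere, and we may assume that $\dot\sigma$ has constant sign. Changing the sign of the unit vector orthogonal to $N(y)$ if $\dot\sigma<0$, we conclude that $y$ is a strip. \hfill$\square$

\section{Oscillating deformations of the edges (proof of Theorem \ref{stab})}\label{s5}

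Suppose that the inequality fails on a set of positive measure. After renumbering, it fails for $i=0$. Shrink $T$ so that it fails everywhere and so that:
\begin{itemize}
\item the set $I=\{0\}\cup\{k=\pm1:\ell_k>0\}$ does not depend on $t$;
\item the maps $x_i$, $i\in I$, and their neighbors are strips as in Theorem \ref{strip} or constant vertices, and (\ref{jend}), (\ref{balance}) hold at every $t$ for $i\in I$;
\item any two of these maps either coincide or have disjoint images.
\end{itemize}
For the last point, first fix the pattern of coincidences among their values, then restrict to a small neighborhood of a density point. Note that $x_{-1},x_0,x_1$ are distinct.

For $i\in I$ and $k=i\pm1$ put $m_{ik}=c_{ik}\ell_i\ell_k$. By (\ref{jend}),
\begin{equation}\label{mik}
\ell_i\,j_i(t,u_{ik})=\ell_i^2+m_{ik},\qquad\<\dot x_k,e_i\>=-m_{ik}/\ell_i.
\end{equation}
Call the pair $(i,k)$ \emph{active} if $k\in I$. In that case $m_{ik}=m_{ki}>0$.

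\medskip

\noindent\textbf{The deformation.} Let $g$ be a smooth nonconstant function of period $1$ with $|g''|<1$, and set $\tilde g(b)=\min_a\big(\frac12(a-b)^2-g(a)\big)$. Then $\tilde g$ is smooth and periodic, $\tilde g''<1$, and
\begin{equation}\label{conj}
g(a)+\tilde g(b)\le\tfrac12(a-b)^2,
\end{equation}
with equality when $b=a-g'(a)$, or equivalently $a=b-\tilde g'(b)$. Denote the mean over a period by a bar. The substitution $b=a-g'(a)$ gives
\begin{equation}\label{means}
\overline{\tilde g'^2}=\overline{g'^2}=:\gamma>0,\qquad\overline g+\overline{\tilde g}=-\gamma/2.
\end{equation}
Put $g_{0k}=g$ and $g_{k0}=\tilde g$ for active pairs, and $g_{ik}=0$ for the others. For $i\in I$ define $\xi_i(t,a)\perp e_i(t)$ by
$$\<\xi_i(t,a),u_{ik}(t)\>=m_{ik}(t)\,g_{ik}(a)\qquad(k=i\pm1),$$
and move $x_i(t)$ to
$$z_i(t)=x_i(t)+\eps^2\xi_i(t,t/\eps).$$
Let $\Gamma=\bigcup_{i\in I}x_i(T)$ and $Y=\bigcup_{i\in I}z_i(T)$. For an active pair, (\ref{second}) and (\ref{mik}) give, uniformly as $\eps\to0$ and $t-t'\to0$,
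\begin{equation}\label{dist}
\begin{aligned}
\tfrac12\big(|z_i(t)-z_k(t')|^2-1\big)={}&m_{ik}(t)\Big(\eps^2g_{ik}(t/\eps)+\eps^2g_{ki}(t'/\eps)-\tfrac12(t-t')^2\Big)\\
&+o\big(\eps^2+(t-t')^2\big).
\end{aligned}
\end{equation}

We claim that for every fixed compact set $Z$ of singular points disjoint from $\Gamma$, possibly empty,
\begin{equation}\label{diam}
\mathrm{diam}(Y\cup Z)\le1+o(\eps^2).
\end{equation}
If not, there are $\eta>0$, a sequence $\eps\to0$, and pairs of points of $Y\cup Z$ at distance at least $1+\eta\eps^2$. We may assume that they converge to two opposite singular points of $\Gamma\cup Z$. If one of the limits is $x_i(t_*)$ with $i\in I$, then by Lemma \ref{angle} the other is $x_k(t_*)$ with $k=i\pm1$. If $(i,k)$ is active, the points are $z_i(t)$ and $z_k(t')$ with $t,t'\to t_*$, and (\ref{dist}) and (\ref{conj}) give a contradiction. If it is not active, the displacement of the first point has component $o(\eps^2)$ along the limiting diameter. The same reasoning applies to the second point, and points of $Z$ are not displaced. Since $B$ has diameter $1$, the distance is then at most $1+o(\eps^2)$. This proves (\ref{diam}).

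Rescale $Y$ by a factor $1-o(\eps^2)$ so that its diameter is at most $1$, and apply Lemma \ref{compl}. We obtain a body $B_\eps$ with support function $s+v$, where $|v|\le C\eps^2$ and $|\nabla v|\le C\eps$. By (\ref{diam}) and the same lemma, for each $Z$ as above,
\begin{equation}\label{near}
\mbox{all points of $Y\cup Z$ are within $o(\eps^2)$ of $B_\eps$.}
\end{equation}
Taking $Z=\{f(u)\}$ shows that $\liminf v(u)/\eps^2\ge0$ whenever $f(u)$ is singular and not in $\Gamma$. Let $W$ be the union of the open arcs $N(x)$, $x\in\Gamma$. By Lemma \ref{angle} it is disjoint from $-W$, so $\int_{\Sp}|\nabla v|^2\ge2\int_W|\nabla v|^2$. From (\ref{basic}), (\ref{omega}) and Fatou's lemma we deduce
\begin{equation}\label{limsup}
\limsup_{\eps\to0}\ \frac1{\eps^2}\int_W\Big(\frac12|\nabla v|^2+\tau^-v\Big)dA\le0.
\end{equation}

\noindent\textbf{The support function on $W$.} Fix $i\in I$, a density point $t_0$ of $T$, and a point $\om=\sum_{k=i\pm1}\psi_ku_{ik}(t_0)$ of the open arc $N(x_i(t_0))$. Let $\ell,e,m_{ik}$ denote the values of $\ell_i,e_i,m_{ik}$ at $t_0$, let $j=j_i(t_0,\om)$, and set
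$$\phi=\sum_k\psi_km_{ik}g_{ik}.$$
By (\ref{mik}), $\ell j=\sum\psi_k(\ell^2+m_{ik})>\phi''$. So there is a unique $a$ with
\begin{equation}\label{phase}
a-\frac{\phi'(a)}{\ell j}=\frac{t_0}\eps.
\end{equation}
Since $t_0$ is a density point, we can choose $t,t_k\in T$ with
$$t=\eps a+o(\eps),\qquad t_k=\eps\big(a-g_{ik}'(a)\big)+o(\eps),$$
and with $t_k=t$ when $(i,k)$ is not active. Let $z=z_i(t)$. Let $y_k$ be the displaced position of $x_k(t_k)$ if this point is in $\Gamma$, and $y_k=x_k(t_k)$ otherwise. By (\ref{near}), $z$ and $y_k$ are within $o(\eps^2)$ of $B_\eps$.

The vectors $\om_k=z-y_k$ have length $1+o(\eps^2)$. For an active pair this follows from (\ref{dist}) and the equality case of (\ref{conj}). For an inactive pair, both displacements are orthogonal to $u_{ik}(t)$. (If $x_k=x_l$ with $l\in I$, then $l\neq i\pm1$, because the two neighbors of $x_i$ are distinct. So the pair leading from $x_l$ to the point $x_i$ is inactive too.) Furthermore $\om_k=u_{ik}(t_0)+O(\eps)$, and by (\ref{mik}) and (\ref{phase})
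$$\sum_k\psi_k\<\om_k,e\>=\sum_k\psi_k\Big(\ell(t-t_0)+\frac{m_{ik}}\ell(t_k-t_0)\Big)+o(\eps)=o(\eps).$$
It follows that
$$\om=\sum_k\psi_k'\om_k+o(\eps)\,e,\qquad\psi_k'=\psi_k+O(\eps)>0.$$

Let $z+d$ be the point of $\pa B_\eps$ with outer normal $\om$. Then $\<d,\om\>\ge-o(\eps^2)$. Since $B_\eps$ has diameter $1$, we also have $2\<d,\om_k\>+|d|^2\le o(\eps^2)$. Summing with the weights $\psi'_k$,
$$-o(\eps^2)\le2\<d,\om\>\le-\Big(\sum_k\psi_k'\Big)|d|^2+o(\eps)|d|+o(\eps^2).$$
Hence $d=o(\eps)$ and $\<d,\om\>=o(\eps^2)$. Now $v(\om)\om+\nabla v(\om)=z+d-x_i(t_0)$, so (\ref{second}) and (\ref{phase}) yield
\begin{equation}\label{asympt}
\frac{v(\om)}{\eps^2}=\phi(a)-\frac{\phi'(a)^2}{2\ell j}+o(1),\qquad\frac{\nabla v(\om)}\eps=\frac{\phi'(a)}j\,e+o(1).
\end{equation}

\noindent\textbf{Averaging.} By dominated convergence, the error terms in (\ref{asympt}) do not contribute to (\ref{limsup}). The main terms are continuous functions of $(t_0,\om,t_0/\eps)$, periodic in the last variable. In the limit, the integrand may therefore be replaced by its mean in that variable. By (\ref{phase}), this is the mean in $a$ with weight $1-\phi''/(\ell j)$. For $v/\eps^2$ and $|\nabla v|^2/\eps^2$ we obtain respectively
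$$\overline\phi+\frac{\overline{\phi'^2}}{2\ell j}\qquad\mbox{and}\qquad\frac{\overline{\phi'^2}}{j^2}.$$
Since $dA=j\,d\theta\,dt$ and $\tau^-=1-\ell/j$, the expression in (\ref{limsup}) converges to
$$\int_T\ \sum_{i\in I}\int_0^{\al_i}\Big(\frac{\overline{\phi'^2}}{2\ell_i}+(j_i-\ell_i)\,\overline\phi\Big)d\theta\ dt.$$
Write $m_k=m_{0k}$, which is zero if $k\notin I$, and recall that $\int(j_i-\ell_i)\psi_k\,d\theta=\la_{ik}$. With sums taken over $k\in I\setminus\{0\}$, the integrand in $t$ is
$$\frac\gamma{2\ell_0}\sum_km_k(P_0m_k+R_0m_{-k})+\sum_k\frac{\gamma P_km_k^2}{2\ell_k}+\sum_km_k\big(\overline g\,\la_{0k}+\overline{\tilde g}\,\la_{k0}\big).$$
The balance law gives $\la_{k0}=\la_{0k}=(P_0m_k+R_0m_{-k})/\ell_0+S_0\ell_0$. By (\ref{means}) the terms in $P_0$ and $R_0$ cancel, and there remains
$$\frac\gamma2\sum_km_k\Big(\frac{P_km_k}{\ell_k}-S_0\ell_0\Big)=\frac{\gamma\,\ell_0^2}2\sum_kc_{0k}\,\ell_k\,(P_kc_{0k}-S_0).$$
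By assumption this is positive on $T$. This contradicts (\ref{limsup}) and proves Theorem \ref{stab}. \hfill$\square$

\end{document}
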